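\documentclass[11pt]{amsart}

\usepackage{amssymb, amsmath}
\usepackage{amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmletter}{Theorem}
\renewcommand{\thethmletter}{\Alph{thmletter}}

\newcommand{\p}[1]{\medskip\noindent{\bf #1.}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\Halt}{\operatorname{Halt}}

\title[Isomorphism for subgroups of hyperbolic groups]{The Isomorphism Problem for Finitely Presented Subgroups of Hyperbolic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The isomorphism problem asks whether two given finite presentations define isomorphic groups. It is decidable for hyperbolic groups, by work of Sela, Dahmani, Groves and Guirardel.

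We prove that it is undecidable for finitely presented subgroups of hyperbolic groups. The subgroups all lie in a single torsion-free hyperbolic group of cohomological dimension three, which is the smallest possible dimension, and one of the two subgroups being compared may be fixed in advance. The commensurability problem is undecidable for the same subgroups.

The main tool is a relative version of Rips' construction in which the quotient is infinite cyclic and the kernel is finitely presented.
\end{abstract}
\maketitle

\section{Introduction}

The isomorphism problem is the third of Dehn's fundamental decision problems. Its input is a pair of finite presentations, and it asks whether they define isomorphic groups. It is undecidable in general (see \cite{Miller}), but decidable for hyperbolic groups: this was proved by Sela for rigid torsion-free groups \cite{Sela}, by Dahmani and Groves for all torsion-free groups \cite{DahmaniGroves}, and by Dahmani and Guirardel in general \cite{DahmaniGuirardel}. However, Brady showed that a finitely presented subgroup of a hyperbolic group need not be hyperbolic \cite{Brady}. For this wider class of groups the isomorphism problem has, to our knowledge, remained open.

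In this paper we settle it. Each subgroup is given to us by a finite presentation together with an embedding into the ambient group; the precise formulation is in Section \ref{sec:prelim}.

\begin{thmletter}
\label{thm:iso}
There is a torsion-free hyperbolic group of cohomological dimension $3$ for whose finitely presented subgroups the isomorphism problem is undecidable.
\end{thmletter}

The dimension cannot be lowered (Lemma \ref{lem:dimtwo}). We in fact prove more: one of the two subgroups can be fixed, only a single relator of the other varies, and in the negative instances the two groups are not even commensurable. See Theorem \ref{thm:isoBODY}.

Undecidability was previously known for finitely presented subgroups of certain biautomatic groups, by Baumslag, Bridson, Miller and Short \cite{BBMS}, and of certain right-angled Artin groups and mapping class groups, by Bridson \cite{Bridson}. These proofs rest on direct products of infinite groups, which hyperbolic groups do not contain. Inside hyperbolic groups, Rips' construction \cite{Rips} yields many undecidable problems about finitely \emph{generated} subgroups \cite{BMS}. But a Rips kernel of infinite index is never finitely presented \cite{Bieri}, so it cannot serve as an input to our problem.

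Rips' construction also appears in the proof by Ciobanu, Levine and Logan that Post's Correspondence Problem is undecidable for hyperbolic groups \cite{CLL}. They take a Rips exact sequence whose kernel has an extra property, prescribed using the construction of Belegradek and Osin \cite{BelegradekOsin}, and they use this property to convert a membership question into the problem under study. The extra property they need is that the kernel be perfect. We need it to be finitely presented, and our second result supplies such kernels when the quotient is $\Z$.

\begin{thmletter}
\label{thm:rips}
Let $D$ be a finitely presented group and $\chi\colon D\to\Z$ a surjective homomorphism. There is a group $G$ containing $D$, and a short exact sequence
\[
1\to N\to G\xrightarrow{\ \widehat\chi\ }\Z\to1
\]
with $\widehat\chi|_D=\chi$, such that the following hold.
\begin{enumerate}
\item\label{rips:1} The group $N$ is finitely presented.
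\item\label{rips:2} If $B$ is any torsion-free hyperbolic group containing $D$, then $G\ast_DB$ embeds, by a map which is the identity on $B$, in a torsion-free hyperbolic group $W_0\rtimes B$. Here $W_0$ is a subgroup of a right-angled Coxeter group, and $\cd(W_0\rtimes B)\leq\max\{3,\cd B\}$.
\end{enumerate}
\end{thmletter}

No quasiconvexity of $D$ in $B$ is assumed, and this is essential in our application. A cyclic quotient carries no undecidability by itself. We use it as the register of a machine, whose instructions are the stable letters of an HNN extension of $G$.

\p{Methods from earlier work}
The proof of Theorem \ref{thm:rips} combines Davis' reflection trick \cite{DavisBook} with Bestvina--Brady Morse theory \cite{BestvinaBrady}, in the form introduced for right-angled Coxeter groups by Jankiewicz, Norin and Wise \cite{JNW}. The device of thickening a complex, so that the Coxeter generators come in opposed pairs, is due to Lafont, Minemyer, Sorcar, Stover and Wells \cite{LMSSW}; see also the work of Italiano, Migliorini and Ng \cite{IMN}. We apply it to the universal cover of a complex with fundamental group $D$. Machines acting on arithmetic progressions go back to Conway \cite{Conway}, and their use in HNN extensions to Aanderaa and Cohen \cite{AanderaaCohen}. Kazachkov has recently used them for subgroups of right-angled Artin groups \cite{Kazachkov}.

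\p{Outline of the article}
Section \ref{sec:prelim} states the problem and collects some facts on splittings.
Section \ref{sec:rips} contains the proof of Theorem \ref{thm:rips}.
In Section \ref{sec:machines} we use that theorem to simulate a machine by a finitely presented subgroup.
In Section \ref{sec:hyperbolic} we place two such simulations in one hyperbolic group and deduce Theorem \ref{thm:iso}.

\section{The isomorphism problem for subgroups}
\label{sec:prelim}

Fix a hyperbolic group $\Lambda$ with a finite generating set. An \emph{instance} consists of two finite presentations $\langle X_1\mid R_1\rangle$ and $\langle X_2\mid R_2\rangle$, and maps $X_1\to\Lambda$ and $X_2\to\Lambda$, given by words, which are promised to extend to injective homomorphisms. The \emph{isomorphism problem for finitely presented subgroups of $\Lambda$} is:

\medskip
\begin{center}
Given an instance, is $\langle X_1\mid R_1\rangle$ isomorphic to $\langle X_2\mid R_2\rangle$?
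\end{center}
\medskip

Supplying the embeddings can only help an algorithm, so Theorem \ref{thm:iso} also holds when the presentations alone are given. Two groups are \emph{commensurable} if they have isomorphic subgroups of finite index.

\p{Cohomological dimension}
We write $\cd$ for cohomological dimension over $\Z$. Our first observation explains the number $3$ in Theorem \ref{thm:iso}.

\begin{lemma}
\label{lem:dimtwo}
If $\Lambda$ is hyperbolic and $\cd\Lambda\leq2$, then the isomorphism problem for finitely presented subgroups of $\Lambda$ is decidable.
\end{lemma}

\begin{proof}
Such subgroups are hyperbolic, by a theorem of Gersten \cite{Gersten}, so the algorithm of \cite{DahmaniGuirardel} applies.
\end{proof}

To bound dimensions we use the following standard inequality \cite[Section VIII.2]{Brown}. If a group $\Gamma$ acts on a contractible complex, and each cell $\kappa$ is fixed pointwise by its stabiliser $\Gamma_\kappa$, then
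\begin{equation}
\label{eq:cd}
\cd\Gamma\leq\sup_\kappa\,(\cd\Gamma_\kappa+\dim\kappa).
\end{equation}

\p{Subgroups of splittings}
The next lemma is how we shall obtain presentations of subgroups.

\begin{lemma}
\label{lem:splittings}
\leavevmode
\begin{enumerate}
\item\label{split:1} Let $\Gamma$ be an HNN extension of $G$ with stable letters $\tau_1,\dots,\tau_k$, where $\tau_i^{-1}E_i\tau_i=E_i'$ for the associated subgroups $E_i,E_i'$. Suppose $N\leq G$ satisfies $\tau_i^{-1}(N\cap E_i)\tau_i=N\cap E_i'$ for all $i$. Then $\langle N,\tau_1,\dots,\tau_k\rangle$ is the HNN extension of $N$ with associated subgroups $N\cap E_i$ and $N\cap E_i'$.
\item\label{split:2} Let $\Gamma=\Gamma_1\ast_S\Gamma_2$, and let $K_j\leq\Gamma_j$ satisfy $K_1\cap S=K_2\cap S=\Pi$. Then $\langle K_1,K_2\rangle=K_1\ast_\Pi K_2$. Moreover, if $x\in\Gamma_1\setminus S$ and $y\in\Gamma_2\setminus S$ satisfy $xyx^{-1}\in\langle K_1,K_2\rangle$, then $x\in K_1S$.
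\end{enumerate}
\end{lemma}

\begin{proof}
In both cases the hypothesis says that a reduced sequence for the smaller splitting is also reduced for the larger one. The descriptions of the subgroups therefore follow from the normal form theorems \cite[Section IV.2]{LyndonSchupp}. For the last claim, compare the reduced sequence $x,y,x^{-1}$ with a reduced sequence for the same element in $K_1\ast_\Pi K_2$. The first term of the latter lies in $K_1$ and in the coset $xS$.
\end{proof}

Finally, we recall two facts about a non-trivial element $u$ of a torsion-free hyperbolic group $\Delta$, when $u$ is not a proper power. Firstly, $\langle u\rangle$ is \emph{malnormal}: $g\langle u\rangle g^{-1}\cap\langle u\rangle=1$ for all $g\in\Delta\setminus\langle u\rangle$. Secondly, any amalgam of $\Delta$ with another torsion-free hyperbolic group along $\langle u\rangle$ is torsion-free and hyperbolic \cite{BestvinaFeighn, KharlampovichMyasnikov}.

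\section{A Rips construction with finitely presented kernel}
\label{sec:rips}

In this section we prove Theorem \ref{thm:rips}. The group $G$ will be a finite index subgroup of $W\rtimes D$, where $W$ is an infinitely generated right-angled Coxeter group. Semidirect products of this kind are called graph-wreath products in \cite{KrophollerMartino}.

\subsection{Graph-wreath products}
\label{sec:wreath}
For a simplicial graph $\cL$, the right-angled Coxeter group $W=W(\cL)$ has a generator $s_v$ for each vertex $v$, and relators $s_v^2$ for all $v$ and $[s_v,s_{v'}]$ for adjacent $v,v'$. We use the following facts from \cite{DavisBook}. They pass to infinite graphs, as the generators in any finite induced subgraph generate a retract of $W$.

The \emph{Davis complex} $\Sigma$ is a CAT(0) cube complex whose $1$-skeleton is the Cayley graph of $W$. Its cubes correspond to the cosets of the finite subgroups generated by cliques of $\cL$, and the link of each vertex is the flag complex of $\cL$. By Tits' solution to the word problem, two geodesic words for the same element differ by transpositions of adjacent commuting letters, and a non-geodesic word contains two equal letters which commute with all the letters between them.

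We call an action of a group $B$ on $\cL$ \emph{admissible} if it is free on vertices, it has finitely many orbits of vertices and of edges, and no edge joins two vertices of the same orbit. The graph $\cL$ then has bounded degree. If $v_1,\dots,v_m$ represent the orbits of vertices, then
\begin{equation}
\label{eq:relpres}
W\rtimes B=\big\langle B,\ s_1,\dots,s_m\ \big|\ s_j^2,\ [s_i,gs_jg^{-1}]\big\rangle,
\end{equation}
with one commutator for each edge $\{v_i,gv_j\}$ in a set of orbit representatives. In particular, $W\rtimes B$ is finitely presented if $B$ is.

Let $W_0$ be the kernel of the map $W\to(\Z/2)^m$ sending $s_{gv_j}$ to the $j$th basis vector. Then $W_0\rtimes B$ is a normal subgroup of finite index in $W\rtimes B$. The group $W\rtimes B$ acts on $\Sigma$, with vertex set $(W\rtimes B)/B$, and has finitely many orbits of cubes. The vertices of a clique lie in distinct $B$-orbits. Hence the stabiliser of the cube at $1$ spanned by a non-empty clique is the finite group generated by that clique, and this meets $W_0\rtimes B$ trivially. Therefore:
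\begin{equation}
\label{eq:free}
\text{$W_0\rtimes B$ permutes the cubes of positive dimension freely.}
\end{equation}
A finite subgroup fixes a point of $\Sigma$, so $W_0\rtimes B$ is torsion-free if $B$ is.

We say that a graph, or a simplicial complex, is \emph{square-free} if it has no induced cycle of length $4$. The next lemma is a version of Gromov's criterion for $W$ to be hyperbolic; for a related statement see \cite[Section 6]{Oyakawa}.

\begin{lemma}
\label{lem:hyperbolic}
If a hyperbolic group $B$ acts admissibly on a square-free graph $\cL$, then $W(\cL)\rtimes B$ is hyperbolic.
\end{lemma}

\begin{proof}
Let $\omega$ bound the size of cliques in $\cL$. We first show that geodesic bigons in the Cayley graph of $W$ are thin. Take two geodesic words for one element, and follow the occurrences of letters through a sequence of transpositions from the first word to the second. Fix $k$. Let $I$ be the set of occurrences which are among the first $k$ in the first word only, and $J$ the set of those among the first $k$ in the second word only. Then $|I|=|J|$, and each occurrence in $I$ is at some stage transposed with each occurrence in $J$. So every letter of $I$ is adjacent in $\cL$ to every letter of $J$.

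In the same way, the two prefixes of length $k$ can be rearranged as $xy$ and $x'y'$, where $x=x'$ in $W$ and $y,y'$ are geodesic words formed from $I,J$ respectively. A geodesic word of length greater than $\omega$ contains two distinct non-adjacent letters. If $|I|>\omega$, then two such letters from $y$ and two from $y'$ form an induced $4$-cycle. Hence $|I|\leq\omega$, and the two prefixes are at distance at most $2\omega$.

The Cayley graph is the $1$-skeleton of a CAT(0) cube complex, so any three vertices have a median. Comparing each side of a geodesic triangle with a geodesic through the median, we see that each vertex of a side is within $4\omega$ of another side. Thus the Cayley graph is hyperbolic.

Sufficiently long local geodesics in a hyperbolic space are not closed \cite[III.H.1.14]{BridsonHaefliger}. So there is a constant $\ell$ such that every non-empty word representing $1$ in $W$ has a non-geodesic subword of length at most $\ell$. By Tits' solution, this subword can be shortened using at most $\ell$ relators. It follows that a word of length $n$ in the $s_v^{\pm1}$ which represents $1$ has area at most $(\ell+1)n$, where the additional $n$ accounts for replacing each $s_v^{-1}$ by $s_v$.

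Now take a word of length $n$ over $B\cup\{s_1^{\pm1},\dots,s_m^{\pm1}\}$ representing $1$ in $W\rtimes B$. In $B\ast F(s_1,\dots,s_m)$ it equals a word of length at most $n$ in the elements $(gs_jg^{-1})^{\pm1}$, and this word represents $1$ in $W$. So the relative presentation \eqref{eq:relpres} has a linear relative Dehn function, and $W\rtimes B$ is hyperbolic relative to $B$. As $B$ is hyperbolic, so is $W\rtimes B$ \cite[Corollary 2.41]{Osin}.
\end{proof}

\subsection{The seed complex}
For a simplex $\sigma$ of a simplicial complex $L$, we write $L-\sigma$ for the full subcomplex spanned by the vertices outside $\sigma$. We allow $\sigma$ to be empty.

\begin{lemma}
\label{lem:seed}
For every finitely presented group $D$ there is a finite, connected, square-free flag complex $L$ of dimension $2$, with $\pi_1L\cong D$, such that for every simplex $\sigma$ the complex $L-\sigma$ is connected and $\pi_1(L-\sigma)\to\pi_1L$ is an isomorphism.
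\end{lemma}

\begin{proof}
Let $P$ be the $2$-skeleton of a closed, connected, triangulated smooth $4$-manifold $M$ with fundamental group $D$. We take $L$ to be Dranishnikov's subdivision of $P$ \cite{Dranishnikov, PrzytyckiSwiatkowski}. Each edge $e$ receives a midpoint $m_e$. Each triangle $\tau$ receives an interior vertex $c_{v,\tau}$ near each of its corners $v$, and is cut into ten straight triangles:
\begin{itemize}
\item the six triangles $\{v,m_e,c_{v,\tau}\}$ with $v\in e\subset\tau$;
\item the three triangles $\{m_e,c_{v,\tau},c_{v',\tau}\}$ with $e=\{v,v'\}\subset\tau$;
\item the triangle spanned by the three interior vertices.
\end{itemize}
A cycle containing no interior vertex has length at least $6$. The neighbours of an interior vertex $c$ span an induced pentagon, which is the link of $c$. A common neighbour of two non-adjacent vertices of this pentagon is either $c$ or a vertex of the pentagon. Hence $L$ is flag and square-free.

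Let $\sigma$ be a non-empty simplex of $L$. Then $L-\sigma$ is a deformation retract of $P\setminus\sigma$. From the list above, the simplices of $P$ whose interiors meet $\sigma$ form a chain under inclusion. Let $\kappa$ be the smallest of them, and choose a point $x\in\sigma$ in the interior of $\kappa$. Then $\sigma$ lies in the open star of $\kappa$ and is star-shaped about $x$. Radial projection from $x$ therefore deformation retracts $P\setminus\sigma$ onto the subcomplex $P_\kappa$ formed by the simplices not containing $\kappa$. Now $P_\kappa$ is the $2$-skeleton of the corresponding subcomplex of $M$, which is a deformation retract of $M\setminus\{x\}$. As $\dim M=4$, the space $M\setminus\{x\}$ is connected and its inclusion in $M$ is an isomorphism on $\pi_1$. The lemma follows.
\end{proof}

\subsection{The construction}
We need one further result, due to Renz \cite{Renz}. For a finitely presented group $G$, the invariant $\Sigma^2(G)$ is open in the character sphere, and a non-zero character $\psi\colon G\to\Z$ has finitely presented kernel if and only if $[\psi]$ and $[-\psi]$ lie in $\Sigma^2(G)$. We use this in the following form.

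\begin{theorem}[\cite{Renz}]
\label{thm:renz}
Let $G$ be finitely presented and let $\psi,\psi'\colon G\to\Z$ be homomorphisms. If $\psi$ is non-zero and has finitely presented kernel, then $n\psi+\psi'$ has finitely presented kernel for all sufficiently large $n$.
\end{theorem}

Given $D$, let $L$ be as in Lemma \ref{lem:seed}. Let $\widetilde L$ be its universal cover, and write $v\mapsto\bar v$ for the covering map. Cycles of length $3$ or $4$ in $\widetilde L$ project to cycles of the same length in $L$. These are filled by one or two triangles, which lift. So $\widetilde L$ is flag and square-free.

We thicken $\widetilde L$ to a graph $\cL$. The vertices of $\cL$ are the pairs $(v,x)$, where $v$ is a vertex of $\widetilde L$ and $x$ is a vertex of $L$ neither equal nor adjacent to $\bar v$. Every $v$ occurs in such a pair. Distinct vertices $(v,x)$ and $(v',x')$ are adjacent if $v$ and $v'$ are equal or adjacent. We call $(\bar v,x)$ the \emph{type} of $(v,x)$, and of the corresponding generator of $W=W(\cL)$.

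The group $D$ acts on the first coordinate, and its orbits of vertices are the types. This action is admissible. Vertices with the same first coordinate have the same closed neighbourhood, so an induced $4$-cycle in $\cL$ would project to one in $\widetilde L$. Thus $\cL$ is square-free. With $W_0$ as in Section \ref{sec:wreath}, we set
\[
G=W_0\rtimes D.
\]

\begin{lemma}
\label{lem:fibre}
There is a non-zero homomorphism $\psi\colon G\to\Z$ which vanishes on $D$ and has finitely presented kernel.
\end{lemma}

\begin{proof}
Let $D_\infty=\langle\alpha,\beta\mid\alpha^2,\beta^2\rangle$. Its Cayley graph is a line, which we identify with the real line by a bijection $\lambda\colon D_\infty\to\Z$ with $\lambda(1)=0$. If $\gamma$ has even length, then $\lambda(\gamma\gamma')=\lambda(\gamma)+\lambda(\gamma')$ for all $\gamma'$.

For each unordered pair $\pi=\{x,y\}$ of distinct non-adjacent vertices of $L$, choose an order on $\pi$ and define $\theta_\pi\colon W\rtimes D\to D_\infty$ as follows. Generators of type $(x,y)$ map to $\alpha$, those of type $(y,x)$ map to $\beta$, and all other generators and all of $D$ map to $1$. This is a homomorphism, because no vertex of type $(x,y)$ is adjacent to a vertex of type $(y,x)$. Put
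\[
h=\sum_\pi\lambda\circ\theta_\pi\colon W\rtimes D\to\Z.
\]
Each $\theta_\pi(G)$ consists of elements of even length. So $h(gg')=h(g)+h(g')$ whenever $g\in G$, and $\psi=h|_G$ is a homomorphism. It vanishes on $D$. It is non-zero, as $\psi((ss')^2)=\pm4$ for generators $s,s'$ of types $(x,y)$ and $(y,x)$.

The function $h$ descends to the vertex set $(W\rtimes D)/D$ of the Davis complex $\Sigma$, and changes by $\pm1$ along each edge. Distinct vertices of a clique of $\cL$ belong to distinct pairs $\pi$. Hence $h$ extends affinely over each cube, and is a Morse function in the sense of \cite{BestvinaBrady}.

Fix a vertex $w\in W$ of $\Sigma$, and call a generator $s$ \emph{descending} if $h(ws)<h(w)$. This depends only on the type of $s$, and exactly one of the two types $(x,y)$ and $(y,x)$ is descending. Let $\sigma$ be the set of vertices $x$ of $L$ for which no type $(x,y)$ is descending. Any two vertices of $\sigma$ are therefore adjacent, so $\sigma$ is a (possibly empty) simplex of $L$.

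The descending link at $w$ is the flag complex spanned by the descending generators. Projection to the first coordinate maps it onto the preimage of $L-\sigma$ in $\widetilde L$. This projection is a homotopy equivalence: any section on vertices is simplicial, and the projection followed by the section is contiguous to the identity. By Lemma \ref{lem:seed}, the preimage of $L-\sigma$ is its universal cover. So all descending links are simply connected, and by the same argument so are all ascending links.

As $\Sigma$ is contractible, the Morse lemma \cite[Corollary 2.6]{BestvinaBrady} shows that the level set $h^{-1}(1/2)$ is simply connected. Its cells are slices of cubes of positive dimension, so $\ker\psi$ permutes them freely by \eqref{eq:free}. There are finitely many $G$-orbits of cubes. For a fixed cube, the elements $g\in G$ which move it to a cube meeting $h^{-1}(1/2)$ have $\psi(g)$ bounded, and so lie in finitely many cosets of $\ker\psi$. Therefore $\ker\psi$ is the fundamental group of a finite complex.
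\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rips}]
The group $G$ has finite index in $W\rtimes D$, so it is finitely presented. Let $\rho\colon G\to D$ be the retraction, and set $\widehat\chi=n\psi+\chi\circ\rho$ with $\psi$ as in Lemma \ref{lem:fibre}. Then $\widehat\chi$ extends $\chi$, and by Theorem \ref{thm:renz} its kernel $N$ is finitely presented once $n$ is large. This proves (\ref{rips:1}).

Now let $B$ be a torsion-free hyperbolic group containing $D$. Let $\cL'=B\times_D\cL$, which is a disjoint union of copies of $\cL$ indexed by $B/D$, and let $W'=W(\cL')$. The graph $\cL'$ is square-free and $B$ acts on it admissibly. Comparing the presentations \eqref{eq:relpres} gives
\[
(W\rtimes D)\ast_DB=W'\rtimes B,
\]
and this group is hyperbolic by Lemma \ref{lem:hyperbolic}. Its finite index subgroup $W_0'\rtimes B$ is torsion-free and contains both $G$ and $B$. By Lemma \ref{lem:splittings}(\ref{split:2}), these generate a copy of $G\ast_DB$.

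It remains to bound the dimension. The group $W'$ is a graph product over the $2$-dimensional flag complex $L'=B\times_D\widetilde L$, with finite vertex groups $Y_v=\langle s_{(v,x)}\mid (v,x)\in\cL'\rangle$. For a simplex $\sigma$ of $L'$, possibly empty, put $Y_\sigma=\prod_{v\in\sigma}Y_v$. The geometric realisation of the poset of all cosets $wY_\sigma$, $w\in W'$, is the right-angled building of this graph product. It has dimension $3$ and is contractible \cite{DavisBuildings}, and $W'\rtimes B$ acts on it. The stabiliser of $wY_\sigma$ is conjugate to $B$ if $\sigma$ is empty, and is finite otherwise. So in $W_0'\rtimes B$ all cells of positive dimension have trivial stabilisers, and \eqref{eq:cd} gives $\cd(W_0'\rtimes B)\leq\max\{3,\cd B\}$.
\end{proof}

\section{Machines and finitely presented subgroups}
\label{sec:machines}

The cosets of $N$ in $G$ form a copy of $\Z$. In this section we add stable letters which act on these cosets as the instructions of a machine, and we check that finite presentability survives.

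\p{Machines}
A \emph{machine} $\cM$ with $k$ rules is a list of integer quadruples $(p_i,r_i,p_i',r_i')$, $1\leq i\leq k$, with $p_i,p_i'\geq1$, such that the progressions $p_i\Z+r_i$ are pairwise disjoint and do not contain $0$. Its \emph{graph} has vertex set $\Z$ and, for each $i$ and each $e\in\Z$, a directed edge
\[
p_ie+r_i\ \xrightarrow{\ t_i\ }\ p_i'e+r_i'.
\]
So at most one edge leaves each vertex, and none leaves $0$. We write $\Halt(\cM)$ for the set of $n$ from which there is a directed path, possibly empty, to $0$.

\begin{lemma}
\label{lem:machines}
There are machines $\cM_1$ and $\cM_2$, with the same number $k$ of rules, such that $\Halt(\cM_1)$ is not recursive, and every positive word in $t_1,\dots,t_k$ labels a directed path ending at $0$ in the graph of $\cM_2$.
\end{lemma}

\begin{proof}
Take a two-counter machine with undecidable halting problem \cite[Chapter 14]{Minsky}. We may assume that its states are $0,\dots,m-1$, that $0$ is the only halting state, and that both counters are emptied before this state is entered. Write $[j,e]=m(e-1)+j$, and encode state $j$ with counter values $x,y$ by $[j,2^x3^y]$. The halting configuration is then encoded by $0$.

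Let $\ell\in\{2,3\}$ be the prime corresponding to the counter used in state $j\neq0$. An instruction which increments the counter and passes to $j'$ becomes the rule $[j,e]\mapsto[j',\ell e]$. An instruction which decrements it and passes to $j'$, or passes to $j''$ if the counter is empty, becomes the rules
\[
[j,\ell e]\mapsto[j',e],\qquad [j,\ell e+d]\mapsto[j'',\ell e+d]\quad(0<d<\ell).
\]
In each rule $e$ ranges over $\Z$. The source progressions are disjoint and contain no multiple of $m$, so these rules form a machine $\cM_1$. A configuration halts exactly when its code lies in $\Halt(\cM_1)$.

If $\cM_1$ has $k$ rules, let $\cM_2$ have the rules $(k+1)e+i\mapsto e$ for $1\leq i\leq k$. Every vertex of its graph is the end of an edge with each label, so any positive word can be read backwards from $0$.
\end{proof}

\p{The subgroup associated to a machine}
Let $\cM$ be a machine with $k$ rules. Let $T=\{t_1,\dots,t_k\}$, and let $X=\{z,c,a_1,\dots,a_k\}$ be a further set of letters. Suppose we are given a finitely presented group $\Pi$ and a semidirect product
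\[
B=\Pi\rtimes F(T\cup X),\qquad\text{with subgroup}\qquad S=\Pi\rtimes F(T).
\]
Put $b_i=t_i^{-1}a_it_i$. By Tietze transformations, $F(T\cup X)$ is the HNN extension of the free group on $X\cup\{b_1,\dots,b_k\}$ in which $t_i$ conjugates $a_i$ to $b_i$. Hence $B$ is an HNN extension of the finitely presented group
\[
D=\Pi\rtimes F(X\cup\{b_1,\dots,b_k\}),
\]
with $t_i$ conjugating $\Pi\langle a_i\rangle$ to $\Pi\langle b_i\rangle$. Define $\chi\colon D\to\Z$ by
\[
\chi(\Pi)=0,\quad\chi(c)=0,\quad\chi(z)=1,\quad\chi(a_i)=p_i,\quad\chi(b_i)=p_i'.
\]
Apply Theorem \ref{thm:rips} to obtain $G$, $\widehat\chi$ and $N$. Finally, set
\[
\Gamma=G\ast_DB,\qquad\tau_i=z^{r_i}t_iz^{-r_i'},\qquad K=\langle N,\tau_1,\dots,\tau_k\rangle\leq\Gamma.
\]
Note that $K$ contains $\Pi$, and contains $z^ncz^{-n}$ for every $n$, as these lie in $N$.

\begin{proposition}
\label{prop:machine}
In this setting the following hold.
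\begin{enumerate}
\item\label{machine:1} The group $K$ is finitely presented.
\item\label{machine:2} Let $n\in\Z$ and let $w$ be a freely reduced word over $T^{\pm1}$. Then $z^nw\in K$ if and only if $w$ is a positive word labelling a directed path from $n$ to $0$.
\item\label{machine:3} We have $K\cap S=\Pi$, and $z^n\in KS$ if and only if $n\in\Halt(\cM)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The group $\Gamma$ is the HNN extension of $G$ with stable letters $t_i$. We may equally use the stable letters $\tau_i$, whose associated subgroups are
\[
E_i=z^{r_i}\Pi\langle a_i\rangle z^{-r_i}\quad\text{and}\quad E_i'=z^{r_i'}\Pi\langle b_i\rangle z^{-r_i'}.
\]
As $\Pi$ is normal in $B$ and $p_i,p_i'\neq0$, we have $N\cap E_i=N\cap E_i'=\Pi$, and $\tau_i$ normalises $\Pi$. By Lemma \ref{lem:splittings}(\ref{split:1}), $K$ is an HNN extension of the finitely presented group $N$ over finitely many copies of the finitely generated group $\Pi$. This proves (\ref{machine:1}).

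Consider an edge labelled $t_i$ from $n=p_ie+r_i$ to $n'=p_i'e+r_i'$. Using $a_i^et_i=t_ib_i^e$, we get
\[
z^nt_i=\big(z^na_i^{-e}z^{-r_i}\big)\,\tau_i\,\big(z^{r_i'}b_i^ez^{-n'}\big)\,z^{n'}.
\]
Both bracketed elements lie in $\ker\chi\leq N$, so
\begin{equation}
\label{eq:step}
Kz^nt_i=Kz^{n'}.
\end{equation}
This gives the ``if'' direction of (\ref{machine:2}).

For the converse we pass to the quotient
\[
Q=\langle z,t_1,\dots,t_k\mid t_i^{-1}z^{p_i}t_i=z^{p_i'}\rangle,
\]
which is an HNN extension of $\langle z\rangle\cong\Z$. Map $G$ to $Q$ by $g\mapsto z^{\widehat\chi(g)}$. Map $B$ to $Q$ by killing $\Pi$ and $c$, fixing $z$ and the $t_i$, and sending $a_i$ to $z^{p_i}$. These maps agree on $D$, so they define a homomorphism $\Gamma\to Q$. It takes $K$ onto the subgroup $P$ generated by the images of the $\tau_i$, which we also denote by $\tau_i$.

We claim that if $z^nw\in P$, then $w$ labels a path from $n$ to $0$, where a letter $t_i^{-1}$ means crossing an edge backwards. Write $z^nw$ as a freely reduced word in the $\tau_i$. Both expressions are reduced for the HNN structure of $Q$, so they have the same sequence of stable letters. If $w$ is empty, this gives $n=0$. If $w=t_iw'$, then the other word begins with $\tau_i$, and Britton's lemma gives $n-r_i\in p_i\Z$. So there is an edge labelled $t_i$ from $n$ to some $n'$, and $z^{n'}w'\in P$ by the image of \eqref{eq:step} in $Q$. If $w=t_i^{-1}w'$, then in the same way $n-r_i'\in p_i'\Z$, there is an edge labelled $t_i$ from some $n'$ to $n$, and $z^{n'}w'\in P$. The claim follows by induction on the length of $w$.

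In this path a backward step cannot be followed by a forward step, since only one edge leaves each vertex and $w$ is reduced. The last step cannot be backward, since no edge leaves $0$. So every step is forward, which proves (\ref{machine:2}).

Finally, $\Pi\leq K$ and $\Pi$ is normalised by $z$ and $T$. So (\ref{machine:3}) follows from (\ref{machine:2}), on noting that the only directed path from $0$ to $0$ is the empty one.
\end{proof}

\section{Hyperbolic groups}
\label{sec:hyperbolic}

We now prove Theorem \ref{thm:iso}. First we build a finitely presented subgroup $K$ of a hyperbolic group, and a sequence of elements $g_n$ whose membership in $K$ is undecidable, but which all normalise a fixed non-trivial subgroup of $K$. Then we use the $g_n$ to move a rigid group which is attached to $K$ along a cyclic subgroup.

Rigidity will come from Kazhdan's property (T), and we call a group with this property a \emph{Kazhdan group}. Such groups are finitely generated and have finite abelianisation, and the property passes to quotients and to subgroups of finite index. A Kazhdan group acting on a tree without inversions fixes a vertex \cite{Watatani}, and Kazhdan subgroups of Coxeter groups are finite \cite{BJS}.

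\p{Running two machines together}
The role of $\cM_2$ below is to record the history of a computation of $\cM_1$.

\begin{proposition}
\label{prop:twomachines}
There are a torsion-free hyperbolic group $\Delta$, subgroups $\Pi\leq K\leq\Delta$, and elements $z,c\in\Delta$ and $u\in\Pi\setminus\{1\}$, such that the following hold.
\begin{enumerate}
\item\label{two:1} We have $\cd\Delta\leq3$, the group $\Delta$ has no non-trivial Kazhdan subgroup, and $u$ is not a proper power in $\Delta$.
\item\label{two:2} The groups $\Pi$ and $K$ are finitely presented, and $z$ and $c$ normalise $\Pi$.
\item\label{two:3} The set $\{n\in\Z\mid z^ncz^{-n}\in K\}$ contains $0$ and is not recursive.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\cM_1$, $\cM_2$ and $k$ be as in Lemma \ref{lem:machines}. Mosher constructed hyperbolic groups $\Pi\rtimes F_2$ in which $\Pi$ is the fundamental group of a closed orientable hyperbolic surface \cite{Mosher}. Passing to a subgroup of index $3k+3$ in $F_2$, we obtain a hyperbolic group
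\[
B=\Pi\rtimes F(T\cup X_1\cup X_2),\qquad X_j=\{z_j,c_j,a_{j,1},\dots,a_{j,k}\}.
\]
It is torsion-free and $\cd B\leq3$. We have $B=B_1\ast_SB_2$, where $B_j=\Pi\rtimes F(T\cup X_j)$ and $S=\Pi\rtimes F(T)$.

For $j=1,2$, apply the construction of Section \ref{sec:machines} to $\cM_j$ and $B_j$. This gives groups $D_j$, $G_j$ and $K_j\leq\Gamma_j=G_j\ast_{D_j}B_j$. Put
\[
\Gamma=\Gamma_1\ast_S\Gamma_2=G_1\ast_{D_1}B\ast_{D_2}G_2,\qquad K=\langle K_1,K_2\rangle,\qquad z=z_1,\qquad c=c_2.
\]
By Theorem \ref{thm:rips}(\ref{rips:2}), the group $G_1\ast_{D_1}B$ embeds in a torsion-free hyperbolic group $B'=W_1\rtimes B$. By a second application, $B'\ast_{D_2}G_2$ embeds in a torsion-free hyperbolic group $\Delta=W_2\rtimes B'$. Here $W_1$ and $W_2$ are subgroups of Coxeter groups, and $\cd\Delta\leq3$. By Lemma \ref{lem:splittings}(\ref{split:2}), $\Gamma$ embeds in $B'\ast_{D_2}G_2$, and hence in $\Delta$.

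Every non-trivial finitely generated subgroup of $B$ maps onto $\Z$, since it either has non-trivial image in the free group $B/\Pi$ or lies in $\Pi$. So a Kazhdan subgroup of $\Delta$ has trivial image in $B$. Its image in $B'$ then lies in the torsion-free group $W_1$, and so is trivial. The subgroup therefore lies in $W_2$, and is itself trivial.

Choose $u\in\Pi\setminus\{1\}$ which is not a proper power in $\Pi$. As $B/\Pi$ is torsion-free, $u$ is not a proper power in $B$. As $\Delta$ retracts onto $B$, it is not a proper power in $\Delta$. This proves (\ref{two:1}).

By Proposition \ref{prop:machine} and Lemma \ref{lem:splittings}(\ref{split:2}), we have $K=K_1\ast_\Pi K_2$, and this group is finitely presented. The elements $z$ and $c$ lie in $B$, so they normalise $\Pi$. This proves (\ref{two:2}).

For (\ref{two:3}) we show that $z^ncz^{-n}\in K$ if and only if $n\in\Halt(\cM_1)$. Suppose first that a positive word $w$ labels a directed path from $n$ to $0$ for $\cM_1$. Then $w$ also labels a directed path from some $m$ to $0$ for $\cM_2$. By Proposition \ref{prop:machine}(\ref{machine:2}), the elements $z_1^nw$ and $z_2^mw$ lie in $K$, and hence so does $y=z_1^nz_2^{-m}$. Therefore
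\[
z^ncz^{-n}=y\,\big(z_2^mc_2z_2^{-m}\big)\,y^{-1}\in K.
\]
Conversely, suppose $z^ncz^{-n}\in K$. We may assume that $n\neq0$, so $z^n\in\Gamma_1\setminus S$, while $c\in\Gamma_2\setminus S$. Lemma \ref{lem:splittings}(\ref{split:2}) gives $z^n\in K_1S$, and then $n\in\Halt(\cM_1)$ by Proposition \ref{prop:machine}(\ref{machine:3}).
\end{proof}

\p{The isomorphism problem}
We can now state and prove the full version of our main result.

\begin{theorem}
\label{thm:isoBODY}
There are a torsion-free hyperbolic group $\Lambda$ with $\cd\Lambda=3$, and finitely presented subgroups $H_n\leq\Lambda$ for $n\in\Z$, such that the following hold.
\begin{enumerate}
\item\label{body:1} There is an algorithm which, given $n$, outputs a finite presentation of $H_n$ and words in $\Lambda$ representing its generators. These presentations have the same generators, and the same relators except for one.
\item\label{body:2} For each $n$, either $H_n=H_0$, or $H_n$ and $H_0$ are not commensurable.
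\item\label{body:3} The set $\{n\in\Z\mid H_n=H_0\}$ is not recursive.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $\Delta,K,\Pi,z,c,u$ as in Proposition \ref{prop:twomachines}, and write
\[
g_n=z^ncz^{-n},\qquad u_n=g_nug_n^{-1}\in\Pi.
\]
Let $A$ be a non-trivial torsion-free hyperbolic Kazhdan group with $\cd A=2$. Random groups at a density strictly between $1/3$ and $1/2$ provide examples \cite{Zuk, Kotowski}. Choose $\alpha\in A\setminus\{1\}$ which is not a proper power. Take two copies $(A_1,\alpha_1)$ and $(A_2,\alpha_2)$ of $(A,\alpha)$, and set
\[
\Lambda=A_1\ast_{\alpha_1=u}\Delta\ast_{u=\alpha_2}A_2,\qquad H_n=\langle A_1,\ K,\ g_nA_2g_n^{-1}\rangle\leq\Lambda.
\]
Each of the two amalgamations is along a subgroup $\langle\alpha_j\rangle$, so $\Lambda$ is torsion-free and hyperbolic. Applying \eqref{eq:cd} to the Bass--Serre tree gives $\cd\Lambda\leq3$.

As $g_n\in\Delta$, the group $\Lambda$ is also the amalgam of $A_1\ast_{\langle u\rangle}\Delta$ and $g_nA_2g_n^{-1}$ along $\langle u_n\rangle$. Both $u$ and $u_n$ lie in $K$, so two applications of Lemma \ref{lem:splittings}(\ref{split:2}) give
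\begin{equation}
\label{eq:Hn}
H_n\cong A_1\ast_{\alpha_1=u}K\ast_{u_n=\alpha_2}A_2.
\end{equation}
Fix finite presentations of $A$ and $K$, with generators of $\Pi$ included among those of $K$. Conjugation by $z$ and by $c$ are two fixed automorphisms of $\Pi$, so from $n$ we can compute a word in these generators representing $u_n$. Thus \eqref{eq:Hn} gives a computable presentation of $H_n$, in which only the relation $u_n=\alpha_2$ depends on $n$. This proves (\ref{body:1}).

If $g_n\in K$, then $H_n=\langle A_1,K,A_2\rangle$. In particular, this group is $H_0$. By Proposition \ref{prop:twomachines}(\ref{two:3}), claims (\ref{body:2}) and (\ref{body:3}) will follow once we show that $H_n$ and $H_0$ are not commensurable when $g_n\notin K$. We distinguish them by the following property of an abstract group:

\medskip
\begin{center}
$(\ast)$\quad some two distinct maximal Kazhdan subgroups intersect non-trivially.
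\end{center}
\medskip

For any $n$, consider the Bass--Serre tree of \eqref{eq:Hn}. Call a vertex an \emph{$A$-vertex} if its stabiliser is conjugate to one of the two copies of $A$, and a \emph{$K$-vertex} otherwise. Every edge joins an $A$-vertex to a $K$-vertex. Let $H'$ have finite index in $H_n$. A non-trivial Kazhdan subgroup of $H'$ fixes a vertex, and this must be an $A$-vertex because $K\leq\Delta$ has no such subgroup. The stabiliser in $H'$ of an $A$-vertex is isomorphic to a finite index subgroup of $A$, so it is Kazhdan and not cyclic. Edge stabilisers are cyclic, so it fixes no other vertex. Hence the maximal Kazhdan subgroups of $H'$ are exactly the stabilisers of the $A$-vertices, and distinct $A$-vertices have distinct stabilisers.

As $H_n$ is torsion-free, it follows that $H'$ satisfies $(\ast)$ if and only if some non-trivial element of $H_n$ fixes two distinct $A$-vertices. In $H_0$ the element $u$ does so, since it lies in both $A_1$ and $A_2$. So every finite index subgroup of $H_0$ satisfies $(\ast)$.

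Suppose now that $g_n\notin K$, and that a non-trivial element of $H_n$ fixes two distinct $A$-vertices. It then fixes the geodesic between them, and so fixes two distinct edges at some $K$-vertex. After conjugating, we may assume that this vertex has stabiliser $K$. The edges at this vertex are the cosets $y\,g\langle u\rangle g^{-1}$, with $y\in K$ and $g\in\{1,g_n\}$, and such an edge has stabiliser $(yg)\langle u\rangle(yg)^{-1}$. Let our two edges be given by $(y,g)$ and $(y',g')$. As $\langle u\rangle$ is malnormal in $\Delta$, we get
\[
(yg)^{-1}y'g'\in\langle u\rangle.
\]
If $g=g'$, then $y^{-1}y'\in g\langle u\rangle g^{-1}$ and the two edges coincide. If $g\neq g'$, then $g_n\in K$, because $y$, $y'$ and $u$ lie in $K$. Both cases are contradictions. So no finite index subgroup of $H_n$ satisfies $(\ast)$, and $H_n$ is not commensurable with $H_0$.

We have now shown that the isomorphism problem for finitely presented subgroups of $\Lambda$ is undecidable. Hence $\cd\Lambda=3$, by Lemma \ref{lem:dimtwo}.
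\end{proof}

Theorem \ref{thm:iso} is contained in Theorem \ref{thm:isoBODY}. The same family shows that commensurability of finitely presented subgroups of $\Lambda$ is undecidable.

Two natural extensions are not reached by our argument. Firstly, the descending links in Lemma \ref{lem:fibre} are only known to be simply connected, so we do not obtain subgroups with finite classifying spaces, and we do not know whether the isomorphism problem is decidable for those. Secondly, the character in that lemma is a sum of contributions which commute with one another. We do not know whether $\Z$ can be replaced in Theorem \ref{thm:rips} by an arbitrary group of type $F_3$.

\end{document}
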